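\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\tr{{\rm tr\,}}
\def\Ent{{\rm Ent}}
\def\bE{\mathbb{E}}
\def\sE{\mathsf{E}}
\def\sT{\mathsf{T}}
\def\bG{\mathbf{G}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\eps{\varepsilon}

\begin{document}

\title{Preparing Thermal States of the Quantum Sherrington-Kirkpatrick and Sachdev-Ye-Kitaev Models in Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider mean-field quantum systems with Gaussian $p$-body couplings and ask whether their free energy is attained by a physical process. We give a sufficient condition in terms of a self-consistent one-site problem. Under this condition, an evolution whose duration does not depend on the system size $N$ turns a product state into a state within relative entropy $\delta N$ of the Gibbs state, for any $\delta>0$. The condition holds for the quantum Sherrington-Kirkpatrick model whenever the local susceptibility of the annealed solution is at most one. It holds for the Sachdev-Ye-Kitaev (SYK) model at all positive temperatures. As a consequence, for every fixed even $p\ge4$, a polynomial-time quantum algorithm reaches a fraction $1-\delta$ of the SYK ground state energy.
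\end{abstract}

\section{Introduction}

Consider $N$ sites that interact through i.i.d.\ standard Gaussian couplings $g=(g_I)$, indexed by the subsets $I=\{i_1<\dots<i_p\}$ of $\{1,\dots,N\}$, where $p\ge2$ is fixed. The Hamiltonian is
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^Nh_i+U_N(g),\qquad U_N(g)=\Big(\frac{(p-1)!}{N^{p-1}}\Big)^{1/2}\sum_Ig_IS_I .
\end{equation}
We treat two cases in parallel.
\begin{itemize}
\item[(a)] \emph{Spins in a transverse field.} Here $S_i=\sigma_i^z$, $h_i=-b\sigma_i^x$ with $b>0$, and $S_I=S_{i_1}\cdots S_{i_p}$. For $p=2$ this is the quantum Sherrington-Kirkpatrick (SK) model.
\item[(b)] \emph{Majorana fermions.} Here $S_i=S_i^*$, $S_iS_j+S_jS_i=2\delta_{ij}$, $h_i=0$, $p$ is even, and $S_I=i^{p/2}S_{i_1}\cdots S_{i_p}$. This is the SYK model \cite{SY,Ki}.
\end{itemize}
With $\tr$ the normalized trace, the quenched and annealed free energies are
\[
f_N=\frac1N\bE\log\tr e^{-\beta H_N},\qquad f_N^{\rm ann}=\frac1N\log\bE\,\tr e^{-\beta H_N}\ \ge f_N .
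\]
We denote the Gibbs state by $\rho_{\beta,N}$ and the relative entropy by $\Ent(\cdot|\cdot)$. The number $\beta^{-1}\Ent(\rho|\rho_{\beta,N})$ is the amount by which the state $\rho$ fails to be optimal in the Gibbs variational principle.

Much is known about the value of the free energy. For the quantum SK model, Crawford \cite{Cr} proved that it converges. Adhikari and Brennecke \cite{AB} wrote the limit as a limit of Parisi formulas for vector spins, and Manai and Warzel \cite{MW1} removed this additional limit. The quenched and annealed values agree for $\beta<1$ \cite{LRRS}. There is glass order at low temperature and weak field \cite{LMRW}, and none at strong field \cite{MW3}; see \cite{MW2} for the phase boundary of a self-overlap corrected model. For the SYK model, the free energy was obtained at high temperature in \cite{GPSZ}. He \cite{He} obtained it at all temperatures, together with the ground state energy.

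These results do not tell us whether the system can be brought to equilibrium. This is the question behind quantum annealing \cite{KN}, and it is particularly prominent for the SYK model, whose low energy states are far from Gaussian states and require large circuits \cite{HO,ACKK}. Hastings and O'Donnell \cite{HO} found a quantum algorithm that reaches a constant fraction of the ground state energy for $p=4$. Dissipative dynamics reaches a fraction of order at least $1/p$ \cite{BCD}. It is expected on physical grounds that the model can be cooled efficiently to any constant temperature; see for instance \cite{MM,AMS}. Schmidhuber and Zlokapa \cite{SZ} recently showed that local thermal expectations can be computed in polynomial time. Their algorithm does not produce the state, and they list thermalization among the open directions. To our knowledge, no efficient algorithm was known to reach a fraction $1-\delta$ of the ground state energy for a fixed $p\ge4$.

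The goal of this paper is to construct such a process for the models \eqref{eq:H}. We start from independent sites, each in equilibrium with a small bath that imitates the rest of the system. We then switch the baths off and the couplings on. This is a real-time version of Guerra's interpolation \cite{Gu}. The difficulty is that the evolution must be slow, and that no bound on gaps or mixing times is available to control errors over long times. We avoid the issue by arranging that, as $N\to\infty$, no site notices the exchange: the total noise acting on it is the same stationary thermal noise throughout. The work can then be computed explicitly, and the second law turns it into a bound on the relative entropy. The idea of adding auxiliary driving to keep a system in equilibrium is familiar from escorted free energy simulations \cite{VJ}.

\section{One-Site Formulation and Main Results}

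Let $\cK$ be the set of functions
\[
G(z)=\int e^{-z\eps}M_G(d\eps),\qquad 0\le\operatorname{Re}z\le\beta,
\]
where $M_G$ is a finite positive measure on $\mathbb R$ with $M_G(-d\eps)=e^{-\beta\eps}M_G(d\eps)$. Such functions satisfy $G(\beta-z)=G(z)$ and $|G|\le G(0)$, and $\cK$ is closed under sums and products. Uniform convergence on $[0,\beta]$ implies weak convergence of the measures.

A \emph{bath} consists of finitely many modes $b_k$, bosonic in case (a) and fermionic in case (b). It has the Hamiltonian $H_B=\sum_ke_kb_k^*b_k$ with $e_k>0$, and the field $\varphi=\sum_k(\bar u_kb_k+u_kb_k^*)$. It couples to a site through $V=S\varphi$ in case (a) and $V=iS\varphi$ in case (b). The thermal two-point function $\Delta$ of the free field $\varphi$ belongs to $\cK$.

Let $Z[\Delta]$ be the partition function of $h+H_B+V$ divided by that of $H_B$, and let $\cG[\Delta](\tau)$ be the Gibbs expectation of $S(\tau)S(0)$. By Wick's theorem,
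\begin{equation}\label{eq:Z}
Z[\Delta]=\tr\sT\Big[e^{-\beta h}\exp\Big(\frac12\int_0^\beta\!\!\int_0^\beta\Delta(|\tau-\tau'|)A(\tau,\tau')\,d\tau d\tau'\Big)\Big].
\end{equation}
Here $\sT$ denotes time ordering, with the sign of the permutation in case (b). The symbol $A(\tau,\tau')=A(\tau',\tau)$ stands for $S(\tau)S(\tau')$ when $\tau$ is the later time. The product $Z[\Delta]\,\cG[\Delta](\tau)$ is given by \eqref{eq:Z} with an additional factor $A(\tau,0)$. Both series are entire functions of $\Delta\in L^1([0,\beta])$. By approximation, for every $\Delta\in\cK$ we have $Z[\Delta]\ge1$, $\cG[\Delta]\in\cK$ and $\cG[\Delta](0)=1$.

We call $G\in\cK$ a \emph{solution} if
\begin{equation}\label{eq:SD}
G=\cG[G^{p-1}],\qquad\text{and we set}\qquad\Phi(G)=\log Z[G^{p-1}]-\frac{p-1}{2p}\,\beta\int_0^\beta G^p\,d\tau .
\end{equation}
This is the paramagnetic equation of Bray and Moore \cite{BM} in case (a), and the Schwinger-Dyson equation in case (b). Solutions exist and $\Phi$ attains its maximum among them (Lemma \ref{lm:upper}). By Wiener's theorem, $M_G$ has no atoms if and only if the real-time correlation $G(it)$ tends to zero in mean square.

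Next we specify the processes that we allow. A \emph{protocol} consists of a time $t_0>0$, a bath with smooth time-dependent couplings $u_k(t)$, and smooth real functions $\vartheta_0,\dots,\vartheta_K$ on $[-t_0,0]$. None of these depends on $N$ or on $g$. Given $g$, we draw independent copies $g^1,\dots,g^K$ and put $g(t)=\vartheta_0(t)g+\sum_{j\ge1}\vartheta_j(t)g^j$. We attach a copy of the bath to each site and start in the product of the Gibbs states of $h+H_B+V(-t_0)$. We evolve from time $-t_0$ to time $0$ with
\begin{equation}\label{eq:Ht}
H(t)=\sum_{i=1}^N\big(h_i+H_{B,i}+V_i(t)\big)+U_N(g(t)),
\end{equation}
and we discard the baths. The \emph{output} $\rho_N=\rho_N(g)$ is the resulting state, averaged over $g^1,\dots,g^K$.

\begin{theorem}\label{thm:main}
Let $\beta>0$. Suppose that $\Phi$ is maximized by a solution $G_*$ whose measure $M_{G_*}$ has no atoms. Then $f_N$ and $f_N^{\rm ann}$ converge to $\Phi(G_*)$, and for every $\delta>0$ there is a protocol with
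\begin{equation}\label{eq:main}
\limsup_{N\to\infty}\frac1N\,\bE\,\Ent(\rho_N|\rho_{\beta,N})\le\delta .
\end{equation}
\end{theorem}

The next two theorems verify the hypothesis.

\begin{theorem}\label{thm:SYK}
Consider the SYK model with a fixed even $p\ge4$ and even $N$, and let $\delta>0$.
\begin{itemize}
\item[(i)] For every $\beta>0$ there is a protocol satisfying \eqref{eq:main}.
\item[(ii)] Let $E_N<0$ be the ground state energy. There is a protocol such that, for all large $N$, the energy of its output satisfies $\bE\,\rho_N(H_N)\le(1-\delta)\,\bE E_N$.
\end{itemize}
In both statements the protocol can be replaced by a quantum algorithm with input $g$ and running time polynomial in $N$.
\end{theorem}

\begin{theorem}\label{thm:SK}
Consider the quantum SK model. The conclusions of Theorem \ref{thm:main} hold if some maximizing solution satisfies $\chi:=\int_0^\beta G_*\,d\tau\le1$. This is the case in particular for $\beta\le\max\{1,b-1\}$.
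\end{theorem}

The condition $\chi\le1$ is the stability criterion for the paramagnet used in the physics literature \cite{BM,MH}. The quantities $\Ent(\rho_N|\rho_{\beta,N})$ and $\rho_N(H_N)-E_N$ are non-negative, so Markov's inequality turns the above bounds into bounds for most realizations of $g$.

Let us point out what is not proved. The accuracy is measured in relative entropy per site, not in trace norm. We give no bound on the dependence of the protocol on $\beta$ and $\delta$. Theorem \ref{thm:SK} does not reach the glass phase, nor any region in which the annealed bound fails to be sharp. The convergence of the SYK free energy is due to \cite{He}; the new part of Theorem \ref{thm:SYK} is the preparation of the states.

\section{Exchanging the Baths for the Couplings and Proof of Theorem \ref{thm:main}}

\subsection*{Contour expectations and the cavity identity}

We use the Kadanoff-Baym contour $\cC$ \cite{KB}. It runs through the points $z=it$ from $t=-t_0$ to $t=0$, returns to $-it_0$, and ends with the \emph{thermal segment} from $-it_0$ to $-it_0+\beta$. We write $t^+,t^-$ for the two points with time $t$, and we assign the time $-t_0$ to the thermal segment. From now on $\sT$ and $A(z,z')$ refer to the order along $\cC$.

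A time-dependent Hamiltonian defines the expectation $\tr\sT[e^{-\int_\cC H\,dz}\,\cdot\,]/\tr\sT e^{-\int_\cC H\,dz}$. It describes the evolution started in the Gibbs state of the Hamiltonian that is placed on the thermal segment. We need two facts.
\begin{itemize}
\item[(F1)] The expectation of a product of unitaries has modulus at most one, by H\"older's inequality.
\item[(F2)] An expectation does not change if the operator with the strictly largest time is moved from $t^+$ to $t^-$, by unitarity.
\end{itemize}

All kernels on $\cC^2$ are symmetric, and we specify them for $z$ later than $z'$. For $G\in\cK$ we put $G(z,z')=G(z-z')$. A \emph{driven bath} is a finite positive measure $W$ on pairs $(e,u)$, where $e\in\mathbb R$ and $u$ is a smooth function of time, such that $W(-e,\bar u)=e^{-\beta e}W(e,u)$. Its kernel is
\begin{equation}\label{eq:D}
D(z,z')=\int\bar u(z)\,u(z')\,e^{-e(z-z')}\,dW .
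\end{equation}
On the thermal segment $u$ equals $u(-t_0)$, unless we set it to zero there explicitly. If $W$ has finite support and does not charge $e=0$, then $D$ is the two-point function of a bath with one mode for each label with $e>0$. General driven baths are limits of these.

Put $(D,A)=\frac12\iint_{\cC^2}DA\,dzdz'$. Integrating out the bath gives the weight $e^{(D,A)}$, as in \eqref{eq:Z}. We denote the resulting one-site expectation by $\sE_D$ and its normalization by $Z[D]$. The latter depends only on the thermal segment. Facts (F1) and (F2) hold for $\sE_D$. Interpolating linearly between two driven baths and using (F1), we get
\begin{equation}\label{eq:lip}
|\sE_DA(z,z')-\sE_{D'}A(z,z')|\le\iint_{\cC^2}|D-D'|\,|dz||dz'| .
\end{equation}

Now take $n$ sites, each with a bath of kernel $D$. Couple them by i.i.d.\ real Gaussian processes $g_I(z)$ with covariance $C(z,z')$, normalized with $N$ as in \eqref{eq:H}. Let $Z_{n,N}$ be the disorder average of $\tr\sT e^{-\int H}$, divided by the partition functions of the free baths. Let $\langle\cdot\rangle_n$ be the corresponding expectation, with numerator and denominator averaged separately. We introduce commuting symbols $\bG(z,z')$ and define a linear functional on polynomials in these symbols by
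\[
\Big\langle\prod_{j=1}^d\bG(z_j,z_j')\Big\rangle_n=\Big\langle\prod_{j=1}^dA_j(z_j,z_j')\Big\rangle_n .
\]
The sites are exchangeable, so any $d$ distinct sites may be used. By (F1), every monomial has expectation of modulus at most one.

\begin{lemma}\label{lm:cavity}
Let $n-N$ be fixed, let $X$ be a monomial in $\bG$, and let $P(A)$ be $1$ or $A(z,z')$. Then
\[
\frac{Z_{n,N}}{Z_{n-1,N}}\,\big\langle P(A_n)X\big\rangle_n=Z[D]\,\Big\langle\sE_D\big(P(A)\,e^{(C\bG^{p-1},A)}\big)\,X\Big\rangle_{n-1}+O(N^{-1}).
\]
The right side is defined by expanding the exponential. For a fixed degree of $X$, the error is uniform in all contour points.
\end{lemma}

\begin{proof}
Under $\sT$ we have $S_I(z)S_I(z')=\prod_{i\in I}A_i(z,z')$, in both cases (a) and (b), and the $A_i$ commute. Averaging the Dyson series over the couplings therefore produces the weight
\[
\exp\Big((p-1)!\,N^{1-p}\sum_I\big(C,\textstyle\prod_{i\in I}A_i\big)\Big).
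\]
Expand the part with $n\in I$. By (F1), the term of order $l$ is bounded by $c^l/l!$. It is a sum over $l(p-1)$ site indices with weights $1/N$. The choices in which all indices are distinct, and differ from the sites of $X$, give the stated term up to a factor $1+O(l^2/N)$. The other choices have total weight $O(l^2/N)$. These errors are summable in $l$.
\end{proof}

\subsection*{Construction of the protocol}

Fix a solution $G_*$ without atoms and write $\Delta_*=G_*^{p-1}$. Let $\eta\in(0,\frac12)$ be small and $s=1-\eta$. Let $T\ge\max\{1,\beta\}$ be a large time scale and $\theta=\beta/2T$. Define $k\in\cK$ by
\begin{equation}\label{eq:k}
k(z)=\frac1{\cos((z-\beta/2)/T)}=\int e^{-z\nu/T}\,\hat k(\nu)\,d\nu,\qquad\hat k(\nu)=\frac{e^{\theta\nu}}{2\cosh(\pi\nu/2)} .
\end{equation}
As $T\to\infty$, $k\to1$ uniformly on $[0,\beta]$. We first solve \eqref{eq:SD} with this damping factor. Since $G_*$ is not known to be a stable fixed point, we stabilize it with the help of a weak additional bath.

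\begin{lemma}\label{lm:fix}
For all large $T$ there are $\Delta_0,G\in\cK$ with $\Delta_0(0)\le2\eta$ such that
\[
G=\cG[\Delta],\qquad\Delta:=\Delta_0+s\,k\,G^{p-1} .
\]
As $T\to\infty$, we have $\Delta\to\Delta_*$ in $L^2([0,\beta])$ and $G\to G_*$ uniformly on $[0,\beta]$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of real $L^2$ functions on $[0,\beta]$ that are symmetric under $\tau\mapsto\beta-\tau$. For a bounded, real, even function $y$, put $R(y)(\tau)=\int y(\eps)e^{-\tau\eps}M_{\Delta_*}(d\eps)$. The range of $R$ is dense in $\mathcal H$. Indeed, if $w\in\mathcal H$ is orthogonal to it, then the entire function $\int_0^\beta w(\tau)e^{-\tau\eps}d\tau$ vanishes $M_{\Delta_*}$-almost everywhere. This measure has no atoms, so $w=0$.

The map $\mathcal F(\Delta)=\cG[\Delta]^{p-1}$ is smooth on a neighborhood of $\Delta_*$ in $\mathcal H$. Its derivative $\mathcal F'$ at $\Delta_*$ has a bounded integral kernel and is therefore compact. Hence there is a bounded linear map $y$ of finite rank, from $\mathcal H$ to the bounded even functions, with $\|s\mathcal F'+\eta R\circ y\|\le\frac14$. Define
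\[
\Psi(\Delta)=s\,k\,\mathcal F(\Delta)+\eta R\big(1+y(\Delta-\Delta_*)\big).
\]
If $k$ is replaced by $1$, then $\Psi$ fixes $\Delta_*$ and its derivative there has norm at most $\frac14$. So there is a closed ball around $\Delta_*$ on which $\|y(\Delta-\Delta_*)\|_\infty\le1$ and on which, for all large $T$, $\Psi$ is a self-map with Lipschitz constant $\frac12$.

On this ball the second term of $\Psi$ lies in $\cK$ and is at most $2\eta$. Thus $\Psi$ preserves the intersection of the ball with the $L^2$-closed set $\{\Delta\in\cK:\Delta(0)\le3\}$. Its fixed point has the required form and lies within distance $2\|\Psi(\Delta_*)-\Delta_*\|\to0$ of $\Delta_*$.
\end{proof}

We now split $\Delta$ into a part supplied by the baths and a part supplied by the other sites. Write $F=G^{p-1}$. For $t\le0$ let
\[
v(t)=-\tanh(t/2T),\qquad a(t)=1/\cosh(t/2T).
\]
With $x=(t-t')/T$, the addition formula for $\cosh$ gives the identity on which the construction rests:
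\begin{equation}\label{eq:key}
k(it-it')\big(1-v(t)v(t')\big)=a(t)a(t')\,\frac{\cosh(x/2)}{\cosh(x+i\theta)}=a(t)a(t')\int e^{-i\nu x}\,\hat m(\nu)\,d\nu .
\end{equation}
Shifting $\nu$ by $\pm i/2$ in \eqref{eq:k}, we find
\[
\hat m(\nu)=\hat m_0(\nu)\,e^{\theta\nu}\Big(\cos\frac\theta2+\sin\frac\theta2\,\tanh\frac{\pi\nu}2\Big),\qquad\hat m_0(\nu)=\frac{\cosh(\pi\nu/2)}{\sqrt2\,\cosh(\pi\nu)} .
\]
Here $\hat m_0$ is an even probability density. Since $\theta\le\frac12$, we have $\hat m>0$ and $|\log(\hat m/\hat m_0)|\le\theta(1+|\nu|)$. Both $\hat m$ and $\hat k$ are bounded by a multiple of $e^{-|\nu|}$.

Classical couplings can only supply an even part of $\hat m$. We therefore put
\[
\hat c(\nu)=s\min\{\hat m(\nu),\hat m(-\nu)\},\qquad\hat n=\hat m-\hat c,\qquad\ell(\nu)=\log\frac{\hat n(\nu)}{\hat n(-\nu)},\qquad\zeta(\nu)=\frac\nu T-\frac{\ell(\nu)}\beta .
\]
If $r=\hat m(\nu)/\hat m(-\nu)\ge1$, then $e^{\ell(\nu)}=1+(r-1)/\eta\le r^{1/\eta}$. It follows that
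\begin{equation}\label{eq:zeta}
|\ell(\nu)|\le2\theta(1+|\nu|)/\eta,\qquad T|\zeta(\nu)|\le2(1+|\nu|)/\eta .
\end{equation}
As $T\to\infty$, $\int\hat c\to1-\eta$ and $\int\hat n\to\eta$.

We define three driven baths, each labelled by $(\eps,\nu)\in\mathbb R^2$:
\[
\begin{array}{llll}
W_1:&e=\eps+\nu/T,&u=v(t),&\text{weight }\ s\,\hat k(\nu)\,d\nu\,M_F(d\eps),\\[2pt]
W_2:&e=\eps+\ell(\nu)/\beta,&u=a(t)e^{i\zeta(\nu)t},&\text{weight }\ s\,\hat n(\nu)\,d\nu\,M_F(d\eps),\\[2pt]
W_3:&e=\eps,&u=a(t)e^{i\nu t/T},&\text{weight }\ s\,\hat c(\nu)\,d\nu\,M_F(d\eps).
\end{array}
\]
In each case $(\eps,\nu)\mapsto(-\eps,-\nu)$ gives the required symmetry. For $W_3$ we set $u=0$ on the thermal segment. Its kernel is then $CF$, where
\[
C(t,t')=s\,a(t)a(t')\int e^{-i\nu(t-t')/T}\,\hat c(\nu)\,d\nu
\]
and $C=0$ if one argument lies on the thermal segment. The function $C$ is a real covariance.

The protocol uses the static bath $\Delta_0$ together with $W_1$ and $W_2$; we call their total kernel $D$. The couplings $g_I(t)$ have covariance $C$. The bath $W_3$ is used only in the analysis. By \eqref{eq:key},
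\begin{equation}\label{eq:match}
D+CF=\Delta\qquad\text{whenever both arguments lie off the thermal segment.}
\end{equation}

Suppose that one argument lies on the thermal segment and the other has time $t$. We have $1-v(t)\le2e^{t/T}$ and $|k(z)|\le ce^{-|\operatorname{Im}z|/T}$. The mismatch in \eqref{eq:match} is therefore at most $c\,e^{-t_0/T}+c\,a(t)a(-t_0)$. Here and below, $c$ may depend on $\eta$ and $T$, but not on $t_0$ or $N$.

Finally, for given $t_0$, we replace the measures defining $D$ and $C$ by finitely supported ones with the same symmetries and with $e\ne0$. We choose them so that the kernels, and the kernels with one factor $u$ replaced by $\dot u$, change by at most $e^{-t_0}$. Then $C$ has finite rank. After a rotation of the Gaussian variables we may assume $g(0)=\sigma g$ with $\sigma^2=C(0,0)$. We have obtained a protocol, and
\begin{equation}\label{eq:err}
\iint_{\cC^2}|D+CF-\Delta|\,|dz||dz'|\le c\,e^{-t_0/3T} .
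\end{equation}

\subsection*{The sites stay in equilibrium}

Since $C$ vanishes on the thermal segment, $\langle\cdot\rangle_N$ is the ordinary disorder average of expectations in the evolving state.

\begin{lemma}\label{lm:stat}
For $j\in\{1,p\}$,
\[
\limsup_{N\to\infty}\ \sup_{z,z'\in\cC}\big|\langle\bG(z,z')^j\rangle_N-G(z,z')^j\big|\le c\,e^{-t_0/3T} .
\]
\end{lemma}

\begin{proof}
Write $\sE=\sE_{D+CF}$. By unitarity $Z_{n,N}=Z[D]^n$ and $Z[D+CF]=Z[D]$. Lemma \ref{lm:cavity} therefore gives, for every monomial $X$,
\begin{equation}\label{eq:exp}
\big\langle(\bG-G)(z,z')\,X\big\rangle_n=\sum_{l\ge0}\frac1{l!}\Big\langle\sE\Big[(A-G)(z,z')\,\big(C(\bG^{p-1}-F),A\big)^l\Big]X\Big\rangle_{n-1}+O(N^{-1}).
\end{equation}
We call the integration points in \eqref{eq:exp} vertices. We have $|C(t,t')|\le c\,a(t)a(t')$, and $a$ is integrable on $(-\infty,0]$. By (F1), the term of order $l$ is at most $c^l/l!$, uniformly in $t_0$.

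For a family $\mathcal Y$ of polynomials of bounded degree, define
\[
\|\mathcal Y\|=\sup_{d,j\ge0}\ \limsup_{N\to\infty}\ \sup_{Y\in\mathcal Y}\ \sup_X|\langle YX\rangle_{N-j}|,
\]
where $X$ runs over the monomials of degree at most $d$. Let $r(t)$ be this quantity for the family of all $(\bG-G)(z,z')$ with both times at most $t$. Let $r_-(t)$ be the same for the family of all differences $\bG(t_1^+,z')-\bG(t_1^-,z')$, where $t_1\ge t$ and the time of $z'$ is smaller than $t_1$. Both functions are monotone and bounded by $2$.

We first show that $r_-=0$. Subtract the identities \eqref{eq:exp} for $z=t_1^+$ and $z=t_1^-$. By (F2), the contribution in which all vertices have time less than $t_1$ cancels. In the remaining contribution, let $t'>t_1$ be the largest vertex time, and let $z''$ be the other vertex of the same pair. By (F2), neither the factor $\sE[\cdots]$ nor $C$ nor $F$ depends on whether the vertex sits at $t'^+$ or at $t'^-$. The two choices carry opposite signs of $dz$. They combine to
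\[
\bG(t'^+,z'')^{p-1}-\bG(t'^-,z'')^{p-1},
\]
which is $\bG(t'^+,z'')-\bG(t'^-,z'')$ times a sum of $p-1$ monomials. Summing over $l$ and using Fatou's lemma, we get $r_-(t)\le c\int_t^0a(t')r_-(t')\,dt'$. Gronwall's inequality gives $r_-=0$.

Now let $z,z'$ have times at most $t$. Since $\sE_\Delta A=G$, the term $l=0$ in \eqref{eq:exp} is at most $ce^{-t_0/3T}$, by \eqref{eq:lip} and \eqref{eq:err}. The contribution in which some vertex has time greater than $t$ vanishes in the limit, by the argument just given and $r_-=0$. In the rest, we factor $\bG-G$ out of one of the terms $\bG^{p-1}-G^{p-1}$. This yields
\[
r(t)\le c\,e^{-t_0/3T}+c\int_{-t_0}^ta(t')\,r(t')\,dt' .
\]
As $a$ is integrable, $r(0)\le ce^{-t_0/3T}$. This proves the claim for $j=1$ and, by factoring $\bG^p-G^p$, for $j=p$.
\end{proof}

\subsection*{The energy balance}

Let $\mathcal V_N$ and $\mathcal U_N$ be the disorder averages of the expectations of $N^{-1}\sum_iV_i(0)$ and $N^{-1}U_N(g(0))$ in the final state. Let $\mathcal W_N$ be the average work per site, that is, the time integral of the averaged expectation of $N^{-1}\dot H(t)$. Put $B=\int_0^\beta G_*^p\,d\tau$.

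\begin{lemma}\label{lm:work}
Take the limits $N\to\infty$, $t_0\to\infty$ and $T\to\infty$, in this order. Then
\[
\limsup\mathcal W_N\le\frac{p-1}{2p}B+c_0\eta,\qquad\limsup|\mathcal V_N|\le c_0\eta,\qquad\limsup|\mathcal U_N|\le c_0,
\]
where $c_0$ depends only on $\beta$.
\end{lemma}

\begin{proof}
By Wick's theorem for the bath and Gaussian integration by parts for the couplings,
\[
\langle V_1(t)\rangle_N=-\int_\cC D(t^+,z)\langle\bG(t^+,z)\rangle_N\,dz,
\]
\[
\frac1N\langle U_N(g(t))\rangle_N=-\frac1p\int_\cC C(t^+,z)\langle\bG(t^+,z)^p\rangle_N\,dz+O(N^{-1}).
\]
The same formulas hold for $\dot V_1(t)$ and $U_N(\dot g(t))$, with the time derivative acting on the factor $\bar u(t)$ in $D$ and on the first argument of $C$. The domains of integration grow only polynomially in $t_0$. So by Lemma \ref{lm:stat} we may replace $\bG$ by $G$, and we may undo the discretization. The couplings then contribute $1/p$ times what the bath $W_3$ would contribute.

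Consider a label $(e,u)$ of a driven bath and a point $\eps'$ of $M_G$. Put $\omega=e+\eps'$ and $\kappa(\omega)=(1-e^{-\beta\omega})/\omega$. By the symmetry of the two measures, their contribution to $D(t^+,z)G(t^+,z)$ is $\bar u(t)u(z)e^{-\omega(it-z)}$ if $z$ is earlier than $t^+$, and $e^{-\beta\omega}$ times this if $z$ is later. Apart from the factor $\bar u(t)$, the integral over $z\in\cC$ equals
\[
i\omega\kappa(\omega)\int_{-t_0}^tu(t')e^{-i\omega(t-t')}dt'+\kappa(\omega)u(-t_0)e^{-i\omega(t+t_0)}=\kappa(\omega)\Big(u(t)-\int_{-t_0}^t\dot u(t')e^{-i\omega(t-t')}dt'\Big).
\]
For $W_3$ the second term on the left is absent. This changes the results below by at most $c\,a(-t_0)$.

Let $d\mathfrak m=\kappa(\omega)\,dW\,M_G(d\eps')$ and $\tilde u(\omega)=\int_{-\infty}^0\dot u(t)e^{i\omega t}dt$. As $t_0\to\infty$, the bath $W$ contributes
\begin{equation}\label{eq:contrib}
-\int\bar u(0)\big(u(0)-\tilde u(\omega)\big)\,d\mathfrak m\qquad\text{and}\qquad\frac12\int\Big(|u(-\infty)|^2-|u(0)|^2+|\tilde u(\omega)|^2\Big)\,d\mathfrak m
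\end{equation}
to the final coupling energy and to the work, respectively. The measure $\mathfrak m$ is invariant under reversing the signs of all labels, and $\kappa\le\beta$ for $\omega\ge0$. When integrating $1$ or $|\tilde u|^2$ against $\mathfrak m$, we may therefore replace $\kappa$ by $2\beta$ to get an upper bound.

We claim that $\int|\tilde u|^2d\mathfrak m\to0$ as $T\to\infty$ for $W_1,W_2,W_3$. After rescaling time by $T$, each $\tilde u$ is a linear combination of Fourier transforms of fixed integrable functions, evaluated at $T(\eps+\eps')+\nu$. By \eqref{eq:zeta}, the coefficients are at most $2(1+|\nu|)/\eta$. So for fixed $\nu$ and $\gamma>0$, we have $\tilde u\to0$ uniformly on $|\eps+\eps'|\ge\gamma$. The weights decay like $e^{-|\nu|}$, and $M_F*M_G=M_{G^p}$ converges weakly to $M_{G_*^p}$. Hence
\[
\limsup_{T\to\infty}\int|\tilde u|^2\,d\mathfrak m\le c(\beta,\eta)\,M_{G_*^p}([-\gamma,\gamma]).
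\]
The right side tends to zero with $\gamma$, because $M_{G_*}$ and its convolution powers have no atoms. This proves the claim.

It remains to collect the other terms in \eqref{eq:contrib}. The total masses of $\mathfrak m$ are as follows.
\begin{itemize}
\item For $W_1$ the mass is $s\int_0^\beta kG^p\to sB$. Here $u(-\infty)=1$ and $u(0)=0$.
\item For $W_3$ the mass is $\sigma^2\int_0^\beta G^p\to s^2B$. Here $u(-\infty)=0$ and $u(0)=1$.
\item For $W_2$ and for $\Delta_0$ the mass is at most $4\beta\eta$ in the limit.
\end{itemize}
The work is thus $\frac s2B-\frac{s^2}{2p}B+O(\eta)$. Only $W_2$ and $\Delta_0$ contribute to $\mathcal V_N$, and $\mathcal U_N\to-s^2B/p$. Since $B\le\beta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\hat\rho$ be the final state of sites and baths for a given path $g(\cdot)$, and let $\rho_B$ be the Gibbs state of the free baths. The evolution is unitary, so $\hat\rho$ has the same entropy as the initial product of Gibbs states. Moreover,
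\[
H_N+\sum_iH_{B,i}=H(0)-\sum_iV_i(0)+(\sigma^{-1}-1)\,U_N(g(0)).
\]
The initial expectation of $U_N(g(-t_0))$ has disorder average zero. Therefore
\[
\frac1N\bE\,\Ent(\hat\rho\,|\,\rho_{\beta,N}\otimes\rho_B)=f_N-\log Z[D]+\beta\big(\mathcal W_N-\mathcal V_N+(\sigma^{-1}-1)\,\mathcal U_N\big).
\]
By monotonicity and convexity of the relative entropy, the left side is at least $N^{-1}\bE\,\Ent(\rho_N|\rho_{\beta,N})$. As $t_0\to\infty$ and then $T\to\infty$, we have $Z[D]\to Z[\Delta_*]$ and $\sigma\to1-\eta$. Given $\delta>0$, we choose $\eta$ small, then $T$ large, and then $t_0$ large. By Lemma \ref{lm:work}, for all large $N$,
\begin{equation}\label{eq:final}
0\le\frac1N\bE\,\Ent(\rho_N|\rho_{\beta,N})\le f_N-\Phi(G_*)+\delta .
\end{equation}
In particular $\liminf f_N\ge\Phi(G_*)$. Since $G_*$ is a maximizer, Lemma \ref{lm:upper} gives $\limsup f_N^{\rm ann}\le\Phi(G_*)$. So both free energies converge to $\Phi(G_*)$, and \eqref{eq:final} implies \eqref{eq:main}.
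\end{proof}

\section{Absence of Atoms and Proof of Theorems \ref{thm:SYK} and \ref{thm:SK}}

\begin{proof}[Proof of Theorem \ref{thm:SYK}]
For $G\in\cK$, let $R_G(w)=\int\frac{1+e^{-\beta\eps}}{2(w-\eps)}M_G(d\eps)$, where $\operatorname{Im}w>0$. In case (b) the one-site Hamiltonian is quadratic. Solving its linear equations of motion gives
\[
R_{\cG[\Delta]}(w)^{-1}=w-4R_\Delta(w)
\]
for finite baths, and by approximation for all $\Delta\in\cK$.

Let $G$ be a solution and suppose that $M_G$ has an atom at $\eps$. It then has one at $-\eps$ too. Since $p-1$ is odd, the measure of $\Delta=G^{p-1}$ has an atom at $\eps$. Hence $|R_\Delta(\eps+iy)|\to\infty$ as $y\downarrow0$, and so $R_G(\eps+iy)\to0$. This contradicts the existence of the atom. Thus no solution has atoms, and (i) follows from Theorem \ref{thm:main}.

For (ii), note that every state $\rho$ satisfies $\beta(\rho(H_N)-E_N)\le\Ent(\rho|\rho_{\beta,N})+\frac N2\log2$. By (i), for every $\beta$ there is a protocol with $\bE(\rho_N(H_N)-E_N)\le2N/\beta$ for large $N$. On the other hand, $-\bE E_N\ge Nf_N/\beta$ for every $\beta$. For small $\beta$, \eqref{eq:Z} shows that every solution has $G=1+O(\beta^2)$ and $\Phi(G)=\beta^2/2p+O(\beta^4)>0$. Hence $-\bE E_N\ge c_1N$ for some $c_1>0$ and all large $N$. Taking $\beta=2/(c_1\delta)$ proves (ii).

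Finally, the initial state of the protocol is a Gaussian state of $O(N)$ fermionic modes. The Hamiltonian \eqref{eq:Ht} is a sum of $O(N^p)$ Majorana monomials with smooth coefficients, and it acts for a constant time. The Jordan-Wigner transformation and a product formula \cite{Ll} give a circuit of polynomial size whose output is within $N^{-p}$ of the exact one in trace norm. By Fannes' inequality and $\bE\|H_N\|=O(N^{(p+1)/2})$, this changes the entropy and the energy by $o(N)$.
\end{proof}

For spins, an atom at zero frequency can occur. The next proof shows that it can only come from a static field in the bath, and then excludes this field by a correlation inequality.

\begin{proof}[Proof of Theorem \ref{thm:SK}]
Let $p=2$, let $G$ be a solution with $\chi\le1$, and write $M=M_G$. We show that $M$ has no atoms.

\emph{Step 0: the one-site problem as a dynamical system.} On the bosonic Fock space over $L^2(M)$, with vacuum $\Omega_B$ and annihilation operators $\mathsf a$, let $L_B=d\Gamma(\eps)$. With $f^\sharp(\eps)=\overline{f(-\eps)}$, define the left and right Araki-Woods fields
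\[
\varphi(f)=\mathsf a^*(f)+\mathsf a(f^\sharp),\qquad\varphi'(f)=\mathsf a^*(e^{-\beta\eps/2}f)+\mathsf a(e^{-\beta\eps/2}f^\sharp).
\]
These commute with each other. Let $\mathfrak M$ be the von Neumann algebra generated by the left fields and by the $2\times2$ matrices, the latter acting on themselves by left multiplication.

We have $\int\eps^2M(d\eps)\le4b^2$, because $\dot S=i[h,S]$. We use the following facts from \cite{DJP,DJ}, valid for form factors with a finite second moment. The operator $K=h+L_B+S\varphi(1)$ is essentially self-adjoint. It defines a dynamics $\alpha_t=e^{itK}\cdot e^{-itK}$ on $\mathfrak M$. The normalized vector $\Omega\propto e^{-\beta K/2}(1\otimes\Omega_B)$ is cyclic, separating and $\beta$-KMS for $\alpha_t$.

Define $L$ by $e^{itL}Y\Omega=\alpha_t(Y)\Omega$. The Dyson series of $\Omega$ shows that $\Omega$ lies in the domain of every power of the number operator. It also shows that $\langle S\Omega,e^{-\tau L}S\Omega\rangle=\cG[G](\tau)=G(\tau)$. So $M$ is the spectral measure of $L$ in the vector $S\Omega$.

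Put $J=(1-e^{-\beta\eps})M$ and $f_t=e^{i\eps t}f$. For bounded $f$ with compact support, the Heisenberg equation for $\varphi(f)$ integrates to
\begin{equation}\label{eq:eom}
\varphi(f)\Omega-e^{-itL}\varphi(f_t)\Omega=i\int_0^t\!\!\int f(\eps)\,e^{i(\eps-L)t'}\,J(d\eps)\,dt'\ S\Omega .
\end{equation}

\emph{Step 1: there is no atom at $\eps_0\ne0$.} Take $f=1_{\{\eps_0\}}$. The left side of \eqref{eq:eom} is bounded in $t$. The component of the right side in $\ker(L-\eps_0)$ has norm $|t|\,|J(\{\eps_0\})|\,M(\{\eps_0\})^{1/2}$. Hence $M(\{\eps_0\})=0$.

\emph{Step 2: the time average of $S$ commutes with $S$.} Let $X\in\mathfrak M$ be the strong limit of the time averages of $\alpha_t(S)$. It is self-adjoint and invariant, and $X\Omega=1_{\{0\}}(L)S\Omega$. Its modular conjugate $X'\in\mathfrak M'$ is invariant too, and $X'\Omega=X\Omega$. The bounded operator $Q=X-X'$ commutes with $L$ and satisfies $QY\Omega=[X,Y]\Omega$ for $Y\in\mathfrak M$.

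Let $f$ be the indicator function of a compact interval $\Lambda$ with $0\notin\Lambda$, and let $w=(1-e^{-\beta\eps})f^\sharp$. Then $\varphi(f_t)=\varphi'(e^{\beta\eps/2}f_t)+\mathsf a(w_t)$. The right fields commute with $X$, so
\[
Q\varphi(f_t)\Omega=X\mathsf a(w_t)\Omega-\mathsf a(w_t)X\Omega .
\]
We claim that $\|\mathsf a(w_t)\psi\|\to0$ in Ces\`aro mean as $t\to\pm\infty$, for $\psi=\Omega$ and for $\psi=X\Omega$. By Step 1 and Wiener's theorem, the probability that the mode $w_t$ is occupied in $\psi$ tends to zero in Ces\`aro mean. It therefore suffices to bound the second moment of its occupation number uniformly in $t$. Now $\mathsf a(w_t)$ and $\mathsf a^*(w_t)$ are combinations of left and right fields. Their fourth moments in $X\Omega=X'\Omega$ are bounded by those in $\Omega$, because left fields commute with $X'$ and right fields with $X$. This proves the claim.

Apply $Q$ to \eqref{eq:eom}, subtract the identities for $t$ and $-t$, and average over $t\in[0,R]$. We obtain $\Theta_R(L)\,QS\Omega\to0$ as $R\to\infty$, where
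\[
\Theta_R(x)=\int_\Lambda\frac{2\big(1-\cos R(\eps-x)\big)}{R(\eps-x)^2}\,|J|(d\eps)\ \ge\ \frac R2\,|J|\Big(\Lambda\cap\Big[x-\frac1R,x+\frac1R\Big]\Big).
\]
By the differentiation theorem for measures, $\liminf_R\Theta_R(x)>0$ for $M$-almost every $x\in\Lambda$. The spectral measure of $QS\Omega$ is dominated by $\|Q\|^2M$. By Fatou's lemma it vanishes on $\Lambda$, and hence on $\mathbb R\setminus\{0\}$. Also $1_{\{0\}}(L)QS\Omega=QX\Omega=[X,X]\Omega=0$. Thus $[X,S]\Omega=0$, and so $[X,S]=0$.

\emph{Step 3: $X$ is a function of the static field.} Being invariant, $X$ commutes with all $\alpha_t(S)$, and hence with $\dot S$. Since $b>0$, $\dot S$ is a non-zero multiple of $\sigma^y$. So $X$ commutes with all $2\times2$ matrices. It commutes with $K$, hence with the conjugates of $K$ by the Pauli matrices, and hence with the average $L_B$ of these four operators.

By Step 1, the kernel of $L_B$ is generated from $\Omega_B$ by the central variable $\varphi(1_{\{0\}})$, whose variance in $\Omega_B$ is $q=M(\{0\})$. Therefore $X$ is a function of $y=-\beta\varphi(1_{\{0\}})$. Since functions of $y$ are invariant, $X$ is the conditional expectation of $S$ given $y$.

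\emph{Step 4: $q=0$.} Suppose that $q>0$, and put $\lambda=\beta^2q$. Consider the Poisson path measure of a spin in the field $b$, as in \cite{Cr,AB}, weighted by $e^{(G-q,A)}$. Since $G-q\ge0$, this is a limit of ferromagnetic Ising chains. Let $\pi$ be the law of the time average $x$ of the path, and put
\[
\mathcal Z(y)=\int e^{xy}\pi(dx),\qquad m=\mathcal Z'/\mathcal Z .
\]
In the state $\Omega$, the variable $y$ has density proportional to $\mathcal Z(y)e^{-y^2/2\lambda}$, and $X=m(y)$. Write $\sE$ for the expectation over $y$. Gaussian integration by parts gives
\begin{equation}\label{eq:ibp}
\sE[y\,m(y)]=\lambda\bar\chi,\qquad\sE[y^2]=\lambda(1+\lambda\bar\chi),\qquad\bar\chi:=\frac{\int x^2e^{\lambda x^2/2}\pi(dx)}{\int e^{\lambda x^2/2}\pi(dx)}=\frac\chi\beta .
\end{equation}
By the GHS inequality \cite{GHS}, the odd function $m$ is concave on $[0,\infty)$. Hence $|m(y)|\le m'(0)|y|$, with strict inequality for large $|y|$. Moreover $m'(0)=\int x^2d\pi\le\bar\chi$. We conclude that
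\[
q=\|X\Omega\|^2=\sE[m(y)^2]<\bar\chi\,\sE[y\,m(y)]=\lambda\bar\chi^2=q\chi^2\le q,
\]
a contradiction. So $M$ has no atoms, and Theorem \ref{thm:main} applies.

It remains to check the explicit region. If $\beta\le1$, then $\chi\le1$ because $G\le1$. In general, Griffiths' second inequality shows that $\chi$ can only increase if the kernel $G$ of the bath is replaced by the constant $1$. For that kernel, \eqref{eq:ibp} holds with $\lambda=\beta^2$ and $\mathcal Z(y)\propto\cosh\sqrt{y^2+\beta^2b^2}$, so that $|m(y)|\le|y|/\beta b$. This gives $\beta b\,\bar\chi\le1+\beta^2\bar\chi$. Hence $\chi\le1/(b-\beta)$ for $b>\beta$, and $\chi\le1$ for $\beta\le b-1$.
\end{proof}

\appendix
\section{The Annealed Upper Bound}

This appendix proves the upper bound used in Theorem \ref{thm:main}. We follow the cavity scheme of Aizenman, Sims and Starr \cite{ASS}. The use of weakly coupled auxiliary modes to force factorization appears, for the SYK model, in \cite{He}.

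\begin{lemma}\label{lm:upper}
The set of solutions is non-empty and compact in the uniform norm on $[0,\beta]$, and $\limsup_Nf_N^{\rm ann}\le\max\{\Phi(G):G\text{ is a solution}\}$.
\end{lemma}

\begin{proof}
We use Lemma \ref{lm:cavity} with $t_0=0$ and $C=1$. Note first that the series for $\cG[\Delta](\tau)$ is Lipschitz in $\tau$, uniformly over bounded $\Delta\in\cK$. This gives compactness.

Let $\eta>0$. Attach to every site modes $b_k$, $k\ge1$, with energies $e_k=1+1/k$ and couplings $u_k$. We draw the real and imaginary parts of $2^ku_k/\sqrt\eta$ independently and uniformly from $[1,2]$. The resulting kernel $\Delta_u$ satisfies $\Delta_u(0)=O(\eta)$. All estimates below are uniform in the number of modes, so they pass to the infinite family.

By the Peierls-Bogoliubov and Jensen inequalities, adding baths or centered Gaussian couplings does not decrease $Z_{n,N}$. Hence $f_N^{\rm ann}\le N^{-1}\log Z_{N,N}$. The increments
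\[
a_N(u)=\log\frac{Z_{N+1,N+1}}{Z_{N,N+1}}-\log\frac{Z_{N,N}}{Z_{N,N+1}}
\]
are bounded, since both ratios are at least one and are given by uniformly convergent series. Therefore $\limsup f_N^{\rm ann}\le\limsup\bE_ua_N(u)$. In the rest of the proof, $\langle\cdot\rangle$ refers to the system with partition function $Z_{N,N+1}$.

\emph{Choice of $u$.} Let $O_k=N^{-1}\sum_iS_ib_{k,i}$, with an additional factor $i$ in case (b). The function $\log Z_{N,N+1}$ is convex in $\operatorname{Re}u_k$ and in $\operatorname{Im}u_k$, and its first derivatives are $O(N)$.The second derivatives are multiples of $N^2$ times the annealed average of the Duhamel two-point function $(O,O)_{\rm Duh}$. Here $O$ is the real or imaginary part of $O_k-\langle O_k\rangle$. After averaging over $u$, these annealed averages are therefore $O(1/N)$ for each $k$.

As $a_N$ is bounded, we can choose $u=u(N)$ such that they tend to zero for every $k$, while $a_N(u)\ge\bE_ua_N-o(1)$. We pass to a subsequence along which $\bE_ua_N$ tends to its upper limit and $u(N)$ converges to some $u$.

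\emph{Factorization.} Fix the disorder, let $\rho$ be the Gibbs density matrix, and put $\|O\|_r^r={\rm Tr}\,|\rho^{1/2r}O\rho^{1/2r}|^r$. These norms are log-convex in $1/r$ \cite{Ko}. We have $\|O\|_2^2\le(O,O)_{\rm Duh}$, since the imaginary-time autocorrelation of $O$ is smallest at $\beta/2$.

Moreover $\|O\|_{2r}$ is bounded for each integer $r$. In case (b) this is clear. In case (a) it follows from the Araki-Lieb-Thirring bound $\|O\|_{2r}^{2r}\le{\rm Tr}\,\rho\,O^{2r}$. The moments of an oscillator coordinate are bounded, as one sees by integrating out the oscillator and using (F1).

Let $X$ be a monomial whose times are at distance at least $\beta/2r$ from $\tau$ modulo $\beta$. By H\"older's inequality, the Gibbs expectation of $\sT[O(\tau)X]$ is at most $\|O\|_r$. Interpolating between $\|O\|_2$ and $\|O\|_{2r}$, we get $\langle(O_k(\tau)-\langle O_k\rangle)X\rangle\to0$. Integrating out the modes $b_{k,i}$, this becomes
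\begin{equation}\label{eq:fact}
\int_0^\beta e^{-e_kx}\,\Big\langle\big(\bG(\tau,\tau-x)-\langle\bG(\tau,\tau-x)\rangle\big)X\Big\rangle\,dx\to0,
\end{equation}
where times are taken modulo $\beta$.

By Lemma \ref{lm:cavity}, every moment of $\bG$ is within $O(1/N)$ of a series that is Lipschitz in any chosen pair of times, uniformly in $N$. Along a further subsequence, all moments therefore converge uniformly to continuous limits. The first moment tends to some $G\in\cK$.

The functions $e^{-e_kx}$ span a dense subspace of $L^2([0,\beta])$. So \eqref{eq:fact} and continuity give $\lim\langle\bG(\tau,\tau')X\rangle=G(\tau,\tau')\lim\langle X\rangle$ for all $X$. In other words, we may replace $\bG$ by $G$ in every series.

\emph{Conclusion.} Lemma \ref{lm:cavity} now gives $Z_{N+1,N+1}/Z_{N,N+1}\to Z[\Delta_u+G^{p-1}]$. Expanding in the difference of the two variances in the same way, we find
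\[
\frac{Z_{N,N}}{Z_{N,N+1}}=\Big\langle\exp\Big(\frac{p-1}p\,(1,\bG^p)\Big)\Big\rangle+O(N^{-1})\ \to\ \exp\Big(\frac{p-1}{2p}\,\beta\int_0^\beta G^p\,d\tau\Big).
\]
In the system with $N+1$ sites, Lemma \ref{lm:cavity} shows that the expectation of $A_{N+1}$ tends to $\cG[\Delta_u+G^{p-1}]$, and that of $A_1$ tends to $G$. The two are equal by exchangeability. We have found $G\in\cK$ with
\[
G=\cG[\Delta_u+G^{p-1}],\qquad\limsup_{N\to\infty}f_N^{\rm ann}\le\log Z[\Delta_u+G^{p-1}]-\frac{p-1}{2p}\,\beta\int_0^\beta G^p\,d\tau .
\]
Now let $\eta\to0$. Along a subsequence $G$ converges uniformly to a solution, and the right side converges to the value of $\Phi$ at this solution.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} A. Adhikari, C. Brennecke, Free energy of the quantum Sherrington-Kirkpatrick spin-glass model with transverse field, arXiv:1912.13041.
\bibitem{ASS} M. Aizenman, R. Sims, S. L. Starr, Extended variational principle for the Sherrington-Kirkpatrick spin-glass model, Phys. Rev. B 68 (2003).
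\bibitem{AMS} A. Almheiri, A. Milekhin, B. Swingle, Universal constraints on energy flow and SYK thermalization, J. High Energy Phys. (2024).
\bibitem{ACKK} E. R. Anschuetz, C.-F. Chen, B. T. Kiani, R. King, Strongly interacting fermions are non-trivial yet non-glassy, Phys. Rev. Lett. (2025).
\bibitem{BCD} J. Basso, C.-F. Chen, A. M. Dalzell, Optimizing random local Hamiltonians by dissipation, preprint (2024).
\bibitem{BM} A. J. Bray, M. A. Moore, Replica theory of quantum spin glasses, J. Phys. C 13 (1980).
\bibitem{Cr} N. Crawford, Thermodynamics and universality for mean field quantum spin glasses, Commun. Math. Phys. 274 (2007).
\bibitem{DJ} J. Derezi\'nski, V. Jak\v si\'c, Return to equilibrium for Pauli-Fierz systems, Ann. Henri Poincar\'e 4 (2003).
\bibitem{DJP} J. Derezi\'nski, V. Jak\v si\'c, C.-A. Pillet, Perturbation theory of $W^*$-dynamics, Liouvilleans and KMS-states, Rev. Math. Phys. 15 (2003).
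\bibitem{GPSZ} D. Gamarnik, F. Pernice, A. Schmidhuber, A. Zlokapa, The free energy limit of the SYK model at high temperature, arXiv:2605.02768.
\bibitem{GHS} R. B. Griffiths, C. A. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, J. Math. Phys. 11 (1970).
\bibitem{Gu} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, Commun. Math. Phys. 233 (2003).
\bibitem{HO} M. B. Hastings, R. O'Donnell, Optimizing strongly interacting fermionic Hamiltonians, STOC 2022.
\bibitem{He} Y. He, Free energy and spectral edge of the SYK model, arXiv:2607.18998.
\bibitem{KB} L. P. Kadanoff, G. Baym, \emph{Quantum Statistical Mechanics}, Benjamin (1962).
\bibitem{KN} T. Kadowaki, H. Nishimori, Quantum annealing in the transverse Ising model, Phys. Rev. E 58 (1998).
\bibitem{Ki} A. Kitaev, A simple model of quantum holography, KITP lectures (2015).
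\bibitem{Ko} H. Kosaki, Applications of the complex interpolation method to a von Neumann algebra: non-commutative $L^p$-spaces, J. Funct. Anal. 56 (1984).
\bibitem{LMRW} H. Leschke, C. Manai, R. Ruder, S. Warzel, Existence of replica-symmetry breaking in quantum glasses, arXiv:2106.00500.
\bibitem{LRRS} H. Leschke, S. Rothlauf, R. Ruder, W. Spitzer, The free energy of a quantum Sherrington-Kirkpatrick spin-glass model for weak disorder, J. Stat. Phys. 182 (2021).
\bibitem{Ll} S. Lloyd, Universal quantum simulators, Science 273 (1996).
\bibitem{MM} J. Maldacena, A. Milekhin, SYK wormhole formation in real time, J. High Energy Phys. (2021).
\bibitem{MW1} C. Manai, S. Warzel, A Parisi formula for quantum spin glasses, arXiv:2403.06155.
\bibitem{MW2} C. Manai, S. Warzel, The quantum Almeida-Thouless line in the self-overlap-corrected quantum Sherrington-Kirkpatrick model, arXiv:2605.19800.
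\bibitem{MW3} C. Manai, S. Warzel, Correlation inequalities for transversal field models with application to quantum glasses, arXiv:2608.23177.
\bibitem{MH} J. Miller, D. A. Huse, Zero-temperature critical behavior of the infinite-range quantum Ising spin glass, Phys. Rev. Lett. 70 (1993).
\bibitem{SY} S. Sachdev, J. Ye, Gapless spin-fluid ground state in a random quantum Heisenberg magnet, Phys. Rev. Lett. 70 (1993).
\bibitem{SZ} A. Schmidhuber, A. Zlokapa, Polynomial-time classical algorithms for mean-field models up to the glass transition, arXiv:2610.06807.
\bibitem{VJ} S. Vaikuntanathan, C. Jarzynski, Escorted free energy simulations: improving convergence by reducing dissipation, Phys. Rev. Lett. 100 (2008).
\end{thebibliography}

\end{document}
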